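\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\setlist[enumerate]{label=\textnormal{(\arabic*)}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\title[The uniqueness threshold for a Stokes-Magneto system]{The uniqueness threshold for weak solutions of a Stokes-Magneto system with fractional diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q35; 35A02; 76W05}
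\keywords{Weak solutions; Uniqueness; Nonuniqueness; Fractional diffusions}

\begin{document}

\begin{abstract}
We study the Stokes-Magneto system in $\R^d$ with viscosity $\Lambda^{2\alpha}$ and resistivity $\Lambda^{2\beta}$, where $0\le\alpha<(d+1)/2$. Global Leray-Hopf solutions exist for all data in $L_2$ and all $\beta>0$, and weak solutions are unique if $\alpha+\beta\ge d/2+1$. Our main result is that this threshold is sharp. If $d\ge3$, $\alpha\ge1$, $\beta<3/2$, and $\alpha+\beta<d/2+1$, then there is a datum from which the unforced system has infinitely many Leray-Hopf solutions. This includes the classical case $d=3$, $\alpha=\beta=1$.
\end{abstract}
\maketitle

\section{Introduction}

A basic question for a fluid model with fractional diffusions is how strong the diffusions must be for solutions of finite energy to be determined by their data. We address it for the Stokes-Magneto system in $\R^d$, $d\ge2$:
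\begin{equation}\label{eq:SM}
\left\{
\begin{aligned}
\Lambda^{2\alpha}u+\nabla\pi&=(b\cdot\nabla)b,\\
\partial_tb+\Lambda^{2\beta}b+(u\cdot\nabla)b&=(b\cdot\nabla)u,\\
\Div u=\Div b&=0,\qquad b(\cdot,0)=b_0 .
\end{aligned}
\right.
\end{equation}
The unknowns are the velocity $u$, the magnetic field $b$, and the total pressure $\pi$, and $\Lambda=(-\Delta)^{1/2}$. Both diffusion coefficients have been scaled to $1$. The system is a resistive version of the magnetic relaxation equations of Moffatt \cite{M85,M21}.

For the Navier-Stokes equations, Jia-\v Sver\'ak \cite{JS15} showed how an instability in similarity variables would lead to nonunique Leray-Hopf solutions. Albritton-Bru\'e-Colombo \cite{ABC22} realized this with an external force. Without a force, there are computer-assisted proofs by Hou-Wang-Yang \cite{HWY25} and Cadiot-Ionescu-Jia-Palasek \cite{CIJP26}, and analytic proofs by Hou-Qin-Song-Zhang \cite{HQSZ26} and Buckmaster-Coiculescu-Li (see the account in \cite{CIJP26}). These results pass to the full MHD system by taking $b=0$. They do not pass to \eqref{eq:SM}, in which $b=0$ forces $u=0$.

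For \eqref{eq:SM} with $\alpha=\beta=1$, McCormick-Robinson-Rodrigo \cite{MRR14} obtained weak solutions for $d=2,3$ and uniqueness for $d=2$. The work closest to ours is that of Kim-Kwon \cite{KK23}. For $1/2<\alpha<(d+1)/2$ and $\beta>0$, they proved global existence of weak solutions if
\begin{equation}\label{eq:KK-existence}
\min\{\alpha+\beta,2\alpha+\beta-1\}>d/2,
\end{equation}
and uniqueness if
\begin{equation}\label{eq:KK-uniqueness}
\beta\ge1\quad\text{and}\quad\min\{\alpha+\beta,2\alpha+\beta-1\}\ge d/2+1.
\end{equation}
Bae-Kwon-Shin \cite{BKS23} then constructed unique mild solutions for data in the critical space $L_{d/(\alpha+\beta-1)}$, in a range of exponents with $\beta>1/2$. For the non-resistive system on the torus, Tan \cite{T23} proved existence and uniqueness for $L_2$-data when $\alpha>d/2+1$. We know of no earlier example of nonuniqueness for \eqref{eq:SM} in the energy class.

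Smooth solutions of \eqref{eq:SM} satisfy
\begin{equation}\label{eq:energy}
\|b(t)\|_2^2+2\int_0^t\left(\|\Lambda^\alpha u\|_2^2+\|\Lambda^\beta b\|_2^2\right)ds=\|b_0\|_2^2 .
\end{equation}
Let $\mathbb P$ be the Leray projection and $\cT=\Lambda^{-2\alpha}\mathbb P\Div$. If $\alpha<(d+1)/2$, then the symbol of $\cT$ is locally integrable. Hence for $F\in L_1$, $\cT F$ is a tempered distribution whose low-frequency part is bounded by $C\|F\|_1$. This leads to the following definition.

\begin{defn}
Let $0\le\alpha<(d+1)/2$, $\beta>0$, and let $b_0\in L_2$ be divergence-free. A \emph{global weak solution} of \eqref{eq:SM} is a pair $(u,b)$ such that $\Div b=0$,
\[
b\in L_\infty(0,T;L_2)\cap L_2(0,T;\dot H^\beta),\qquad u=\cT(b\otimes b)\in L_2(0,T;\dot H^\alpha)
\]
for all $T<\infty$, and $\partial_tb+\Lambda^{2\beta}b=\Div(u\otimes b-b\otimes u)$, $b(0)=b_0$ in the sense of distributions. It is a \emph{Leray-Hopf solution} if \eqref{eq:energy} holds with $\le$ for all $t>0$.
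\end{defn}

We always take the weakly continuous representative of $b$. For $\alpha>1/2$, this is the notion of weak solution used in \cite{KK23}, by the solution formula in \cite[Section 3.3]{KK23}. Our first theorem removes the condition \eqref{eq:KK-existence}.

\begin{thm}\label{thm:existence}
Let $d\ge2$, $0\le\alpha<(d+1)/2$, and $\beta>0$. Then \eqref{eq:SM} has a Leray-Hopf solution for every divergence-free $b_0\in L_2$.
\end{thm}

The second replaces \eqref{eq:KK-uniqueness} by the single condition suggested by scaling.

\begin{thm}\label{thm:uniqueness}
Let $d\ge2$, $0\le\alpha<(d+1)/2$, and $\alpha+\beta\ge d/2+1$. Then \eqref{eq:SM} has exactly one global weak solution for every divergence-free $b_0\in L_2$. It satisfies $b\in C([0,\infty);L_2)$ and \eqref{eq:energy}.
\end{thm}

The third, which is our main result, shows that this condition is sharp.

\begin{thm}\label{thm:nonuniqueness}
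Let $d\ge3$ and
\[
1\le\alpha<\frac{d+1}2,\qquad0<\beta<\frac32,\qquad\alpha+\beta<\frac d2+1 .
\]
Let $2\le q<d/(\alpha+\beta-1)$. Then there is a divergence-free $b_0\in L_2\cap L_q$, of arbitrarily small norm and smooth away from the origin, for which \eqref{eq:SM} has infinitely many Leray-Hopf solutions. Each of these solutions is smooth and satisfies \eqref{eq:energy} on some interval $(0,T]$.
\end{thm}

\begin{rem*}
(a) Let $d=3$ and $1\le\alpha<2$. Then $\alpha+\beta<5/2$ implies $\beta<3/2$. Therefore Leray-Hopf solutions are unique for all $L_2$-data \emph{if and only if} $\alpha+\beta\ge5/2$. In particular, the uniqueness theorem of \cite{MRR14} fails in $\R^3$.

(b) For $d=3$ and $\alpha=\beta=1$, every $q\in[2,3)$ is allowed, whereas \cite{BKS23} gives a unique mild solution for data in $L_3$.

(c) When $\alpha+\beta<d/2+1$, we do not decide the cases $d=2$, $\alpha<1$, or $\beta\ge3/2$.
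\end{rem*}

Theorems \ref{thm:existence} and \ref{thm:uniqueness} have short proofs by classical methods. For Theorem \ref{thm:nonuniqueness}, we take a datum that is tangent to the spheres $|x|=r$ and oscillates in $r$ faster and faster as $r\to0$. On average, its heat flow acts as a surface tension on each sphere, and this force is a gradient. In $\R^3$, translations and conformal motions of the spheres cost no energy to second order. Where a sphere is stretched, however, the oscillations are compressed and diffuse faster. The tension then drops and the stretching increases. We turn this mechanism into an unstable eigenvalue of an averaged self-similar problem, and transfer the instability to \eqref{eq:SM} in Lagrangian coordinates.

Several ingredients come from earlier work. The passage from instability to nonuniqueness is the idea of \cite{JS15}. Using a large amplitude to dominate the scaling terms goes back to Vishik; see \cite{ABC22}. Coiculescu-Palasek \cite{CP25} used oscillating data whose heat flow acts through its averaged stress. The displacement formulation is that of the MHD energy principle \cite{BFKK58}, the commutator in Lemma \ref{lem:commutator} is of DiPerna-Lions type \cite{DL89}, and the final step is a shooting argument of Wa\.zewski type.

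Section \ref{sec:prelim} collects notations and basic estimates. Section \ref{sec:data} introduces the datum, and Section \ref{sec:linear} studies the equations linearized about its heat flow. The three theorems are proved in Sections \ref{sec:existence}, \ref{sec:uniqueness}, and \ref{sec:nonuniqueness}. The Appendix contains the estimates for the heat flow.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
We write $(\nabla v)_{ij}=\partial_jv^i$, $(v\otimes w)_{ij}=v^iw^j$, and $(\Div F)^i=\partial_jF_{ij}$, summing over repeated indices. We also set $\langle x\rangle=1+|x|$ and
\begin{gather*}
\{v,w\}=(w\cdot\nabla)v-(v\cdot\nabla)w,\\
r=|x|,\qquad\omega=x/r,\qquad P=I-\omega\otimes\omega,\qquad v_{rr}=\omega\cdot(\nabla v)\omega .
\end{gather*}
The frequency variable is $k$, and $\Lambda$ has symbol $|k|$. The Fourier truncation to $|k|\le R$ is $\mathcal S_R$. The multiplier $Q_\delta$ has symbol $\varphi(\delta k)$, where $\varphi\in C_c^\infty$ is radial and equals $1$ near $0$.

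\subsection{The fractional Stokes operator}
The operator $\cR=\nabla\cT$ has a symbol that is homogeneous of degree $2-2\alpha$ and smooth off the origin. It annihilates $fI$ for scalar $f$.

\begin{lem}\label{lem:Stokes}
Let $1\le\alpha<(d+1)/2$, $d<p<\infty$, and $1/p_*=1/p+(2\alpha-2)/d$.
\begin{enumerate}
\item We have $\|\cR F\|_p\lesssim\|F\|_{p_*}$ and
\[
\|(I-Q_\delta)\cR F\|_p\lesssim\min\{\delta^{2\alpha-2}\|F\|_p,\ \delta^{2\alpha-1}\|\mathbb P\Div F\|_p\}.
\]
\item If $s>2\alpha-2$, then $F\mapsto Q_\delta\cR(\langle x\rangle^{-s}F)$ is compact on $L_p$.
\item If $\alpha=1$ and $W$ is Lipschitz, then $[W,(I-Q_\delta)\cR]$ has norm $\lesssim\delta\|\nabla W\|_\infty$ on $L_p$.
\item If $\Phi_t$ is the flow of a divergence-free field $u$ that is smooth in $x$, then
\[
\big\|\big(\cR(F\circ\Phi_t^{-1})\big)\circ\Phi_t-\cR F\big\|_p\lesssim\|F\|_{p_*}\int_0^t\|\nabla u\|_\infty\,ds .
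\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from the Mikhlin and Hardy-Littlewood-Sobolev theorems. The map $F\mapsto Q_\delta(\langle x\rangle^{-s}F)$ is compact from $L_p$ to $L_{p_*}$ by H\"older's inequality and the Kolmogorov-Riesz theorem, which gives (2). In (3), the kernel of $(I-Q_\delta)\cR$ is $O(|z|^{-d}\langle z/\delta\rangle^{-2})$, so Young's inequality applies.

For (4), the time derivative of the conjugated operator is the conjugate of $[u\cdot\nabla,\cR]$. This commutator has norm $\lesssim\|\nabla u\|_\infty$ from $L_{p_*}$ to $L_p$. For $\alpha=1$, that is Calder\'on's commutator theorem \cite{C65}. For $\alpha>1$, it holds because the kernel is $O(\|\nabla u\|_\infty|z|^{2\alpha-2-d})$.
\end{proof}

\subsection{The fractional heat semigroup}
Let $K_\tau$ be the kernel of $S(\tau)=e^{-\tau\Lambda^{2\beta}}$. A dyadic decomposition of the symbol gives the standard bounds
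\begin{equation}\label{eq:kernel}
|z|^i|\nabla^iK_\tau(z)|\lesssim\bar K_\tau(z):=\tau^{-d/(2\beta)}\langle\tau^{-1/(2\beta)}z\rangle^{-d-2\beta}\qquad(i=0,1,2).
\end{equation}
Treating the region $|x-z|<|x|/2$ separately, we also find that
\begin{equation}\label{eq:power}
\bar K_\tau*(\delta+|\cdot|)^{-s}\lesssim(\delta+\tau^{1/(2\beta)}+r)^{-s}\qquad(0\le s<d,\ \delta\ge0).
\end{equation}
Define
\begin{align*}
\cC_\tau(v,w)(x)&=\int K_\tau(x-x')[\nabla v(x')-\nabla v(x)]w(x')\,dx'\\
&\quad-\int\nabla K_\tau(x-x')\cdot[v(x')-v(x)]\,w(x')\,dx',\\
(\cA_\tau f)(x)^2&=f(x)^2+\int\bar K_\tau(z)\Big[f(x-z)^2+\int_0^1f(x-\lambda z)^2d\lambda\Big]dz .
\end{align*}
If $\Div v=0$, then $\cC_\tau(v,w)=S(\tau)\{v,w\}-\{v,S(\tau)w\}$. Since $(\cA_\tau f)^2$ is the convolution of $f^2$ with a finite measure, $\cA_\tau$ is bounded on $L_p$ for $2\le p\le\infty$, uniformly in $\tau$. For the same reason, if $W\ge0$ is bounded and Lipschitz and $\ell>0$, then
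\begin{equation}\label{eq:A-weight}
\|W(\cdot/\ell)\cA_\tau f\|_p\le C\|W(\cdot/\ell)f\|_p+C_W\Big(\int\bar K_\tau(z)\min\{1,|z|/\ell\}\,dz\Big)^{1/2}\|f\|_p .
\end{equation}
The last integral tends to $0$ as $\tau^{1/(2\beta)}/\ell\to0$.

\begin{lem}\label{lem:commutator}
We have $|\cC_\tau(v,w)|\lesssim(\bar K_\tau*|w|^2)^{1/2}\cA_\tau|\nabla v|$. If $w=\Div\Psi$ with $\Psi$ antisymmetric, then $w$ may be replaced on the right by $\tau^{-1/(2\beta)}\Psi$.
\end{lem}

\begin{proof}
The first bound follows from \eqref{eq:kernel}, the Cauchy-Schwarz inequality, and
\[
|v(x-z)-v(x)|\le|z|\int_0^1|\nabla v(x-\lambda z)|\,d\lambda .
\]
For the second, integrate by parts in $x'$. Second derivatives of $v$ occur only in $\Psi_{jl}\partial_j\partial_lv$, which is zero. The other terms are estimated as before, using $|\nabla K_\tau|+|z||\nabla^2K_\tau|\lesssim\tau^{-1/(2\beta)}\bar K_\tau$.
\end{proof}

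\subsection{Product estimates}
Let $[f]_\vartheta=\|f\|_2^{1-\vartheta}\|f\|_{H^\beta}^\vartheta$ and
\[
\mathcal Q(b_1,b_2,b_3,b_4)=\big\langle\{\cT(b_1\otimes b_2),b_3\},b_4\big\rangle .
\]

\begin{lem}\label{lem:product}
Under the assumptions of Theorem \ref{thm:uniqueness}, $|\mathcal Q(b_1,b_2,b_3,b_4)|$ is bounded by a finite sum of terms $C\prod_{i=1}^4[b_i]_{\vartheta_i}$ with $0<\vartheta_i<1$ and $\sum\vartheta_i=2$.
\end{lem}

\begin{proof}
Let $s_*=d/2+1-\alpha\le\beta$, so that $\|f\|_{\dot H^{\vartheta s_*}}\le[f]_\vartheta$. By the Sobolev and H\"older inequalities,
\begin{equation}\label{eq:product}
\|fg\|_{\dot H^{-s}}\lesssim\|f\|_{\dot H^{d/4-s/2}}\|g\|_{\dot H^{d/4-s/2}}\qquad(0\le s<d/2).
\end{equation}
We claim that for some $0<\vartheta<1$,
\begin{equation}\label{eq:product2}
\|fg\|_{\dot H^{1-\alpha}}\lesssim[f]_\vartheta[g]_{1-\vartheta}+[f]_{1-\vartheta}[g]_\vartheta .
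\end{equation}
If $\alpha\ge1$, this is \eqref{eq:product} with $\vartheta=1/2$. If $\alpha<1$, the left side is $\lesssim\|\hat f\|_1\|g\|_{\dot H^{1-\alpha}}+\|f\|_{\dot H^{1-\alpha}}\|\hat g\|_1$, and we take $\vartheta=d/(2s_*)$.

Let $u=\cT(b_1\otimes b_2)$. Then $\|u\|_{\dot H^\alpha}\lesssim\|b_1\otimes b_2\|_{\dot H^{1-\alpha}}$ and
\[
|\langle(b_3\cdot\nabla)u,b_4\rangle|\le\|u\|_{\dot H^\alpha}\|b_4\otimes b_3\|_{\dot H^{1-\alpha}},
\]
so \eqref{eq:product2} handles this part of $\mathcal Q$. Since $\Div u=0$, we have
\[
|\hat u(k-k')\cdot k'|=|\hat u(k-k')\cdot k|\le|\hat u(k-k')||k|^{1/2}|k'|^{1/2}.
\]
Hence \eqref{eq:product} gives, for $0\le s<d/2$,
\[
|\langle(u\cdot\nabla)b_3,b_4\rangle|\lesssim\|u\|_{\dot H^s}\|b_3\|_{\dot H^{s'}}\|b_4\|_{\dot H^{s'}},\qquad s'=\tfrac12(d/2+1-s).
\]
If $\alpha<d/2$, take $s=\alpha$, so that $s'=s_*/2$. Otherwise take $2\alpha-1-d/2<s<d/2$. Then $0<s'<s_*$, and \eqref{eq:product} gives $\|u\|_{\dot H^s}\lesssim\|b_1\|_{\dot H^{s_*-s'}}\|b_2\|_{\dot H^{s_*-s'}}$.
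\end{proof}

\section{Fractional heat flow of oscillating data}\label{sec:data}

In Sections \ref{sec:data}, \ref{sec:linear}, \ref{sec:nonuniqueness} and the Appendix, the assumptions of Theorem \ref{thm:nonuniqueness} are in force. Choose $0<m<\min\{1,\beta\}$ so small that
\[
\gamma:=\beta(1+m)<3/2\quad\text{and}\quad\sigma:=\alpha-1+\gamma<d/q\le d/2 .
\]
Set
\[
\theta=\frac1{2\gamma},\qquad\kappa=\frac{2\gamma}3,\qquad c=\frac{1+\kappa}2,\qquad\eta=\frac{(c-\kappa)m\theta}5,
\]
so that $0<\kappa<c<1$. Fix $p>d$ with $d/p\le\beta\eta/2$, and let $p_*$ be as in Lemma \ref{lem:Stokes}. Note that $d/p<2\gamma-m$. For $0<t\le1$, let
\[
\ell=t^\theta,\qquad N=t^{-1/(2\beta)}=\ell^{-1-m},\qquad L=N\ell=\ell^{-m},\qquad y=x/\ell .
\]
At time $t$, the main part of the field will lie at $r\approx\ell$ and have frequency about $N$.

Let $n_0=d(d-1)/2$, and let $\Omega_0,\Omega_1,\dots$ run with period $n_0$ through the matrices $e_i\otimes e_l-e_l\otimes e_i$, $i<l$. Then
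\begin{equation}\label{eq:isotropy}
\sum_{n<n_0}\Omega_n^2=-(d-1)I,\qquad\sum_{n<n_0}\Omega_n\omega\otimes\Omega_n\omega=P .
\end{equation}
Fix an integer $n_1\ge1/(1-c)$. Define finitely many coefficients $\lambda_n\ge0$ and phases $\phi_n$ by
\[
\sum_n\lambda_n^2z^n=2n_0^{1-n_1}(1+z+\dots+z^{n_0-1})^{n_1},\qquad\phi_n(r)=\frac{r^{-m}}m+nr^{-cm}.
\]
Take $\chi\in C_c^\infty(1/2,2)$ with $\sum_{j\in\mathbb Z}\chi(2^jr)=1$, and let $N_j=2^{j(1+m)}$. Let $\Delta_j$ have symbol $\psi(|k|/N_j)$, where $\psi\in C_c^\infty(0,\infty)$ equals $1$ at $|\phi_n'(r)|/N_j$ whenever $j\ge0$ and $1/4\le2^jr\le4$. For an amplitude $G>0$, define
\begin{equation}\label{eq:datum}
b_0=\sum_{j\ge0}b_{0,j},\qquad b_{0,j}=\sqrt G\,\Delta_j\Big[\chi(2^jr)\,r^{-\sigma}\sum_n\lambda_n\cos\phi_n(r)\,\Omega_n\omega\Big].
\end{equation}
Let $\bar b=S(t)b_0$ and $\bar b_j=S(t)b_{0,j}$. Finally, define the radial functions
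\[
\mu(r)=r^{-2\gamma},\qquad\rho(r)=r^{-2\sigma}e^{-2\mu(r)},\qquad\pi_\infty(r)=(d-1)\int_r^\infty\rho(s)\frac{ds}s .
\]
Implicit constants may depend on all these parameters. The next lemma is proved in the Appendix.

\begin{lem}\label{lem:background}
The field $b_0$ is divergence-free, smooth off the origin, and in $L_2\cap L_q$. There is $c_0\in(0,1)$ such that the following hold for $0<t\le1$.
\begin{enumerate}
\item $\bar b_j=\Div\Psi_j$ with $\Psi_j$ antisymmetric, and $|\bar b_j|+N_j|\Psi_j|\lesssim2^{j\sigma}\langle2^jr\rangle^{-d}$.
\item $|\bar b|\lesssim r^{-\sigma}e^{-c_0t\mu(r)}+r\langle r\rangle^{-d-1}\lesssim(\ell+r)^{-\sigma}$.
\item $\Div(\bar b\otimes\bar b)=\Div(\bar\pi I+E)$, where $|\bar\pi|\lesssim(\ell+r)^{-2\sigma}$,
\[
|E|\lesssim(\ell+r)^{cm-2\sigma},\qquad|\nabla\bar\pi|+|\Div(\bar b\otimes\bar b)|\lesssim\ell^{-2\sigma-1}.
\]
\item Let $\mathcal M_{il}$ have symbol $k_ik_l|k|^{2\beta-2}$. On compact subsets of $\{y\ne0\}$, as $t\to0$,
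\[
\ell^{2\sigma}\bar\pi\to G\pi_\infty(y)\quad\text{and}\quad\ell^\sigma\big(t\mathcal M_{il}\bar b-\mu(y)\omega_i\omega_l\bar b\big)\to0
\]
uniformly, and $\ell^{2\sigma}\bar b\otimes\bar b\to G\rho(y)P$ weakly-$*$ in $L_\infty$.
\end{enumerate}
\end{lem}

\section{Linearized equations}\label{sec:linear}

\subsection{The linearized and averaged operators}
Let $X$ be the space of vector fields modulo constants with norm $\|\nabla v\|_p$, and let $X_0$ be its divergence-free subspace. Divergence-free Schwartz fields are dense in $X_0$. For $\nu>0$ and $0<T\le1$, let $Y$ be the space of fields $v(x,t)$ with finite norm
\[
\|v\|_Y=\esssup_{0<t<T}t^{-\nu}\|\tilde v(t)\|_X,\qquad\tilde v(y,t)=\frac t\ell\,v(\ell y,t).
\]
All constants below are independent of $T$. To $v\in Y$ we associate
\begin{gather*}
\xi=\int_0^tv\,ds,\qquad\zeta=\int_0^t\xi\,ds,\qquad Z[v](t)=\Big(\frac{\xi(\ell\,\cdot,t)}\ell,\frac{\zeta(\ell\,\cdot,t)}{t\ell}\Big),\\
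g[v](t)=\int_0^t\cC_{t-s}(v(s),\bar b(s))\,ds,\qquad M(t)=\int_0^t\cA_{t-s}|\nabla v(s)|\,ds .
\end{gather*}
Then $|\nabla\xi|\le M$, $|\nabla\zeta|\le tM$, and $\|M(t)\|_p\lesssim t^\nu\ell^{d/p}\|v\|_Y$. As Lemma \ref{lem:nonlinear} will show, the linearization of \eqref{eq:SM} in Lagrangian coordinates is $v=\cL v$, where
\[
\cL v=\cT\Sigma[v],\qquad\Sigma[v]=\bar\pi\nabla\xi^T+\nabla\xi\,(\bar b\otimes\bar b)+g[v]\otimes\bar b+\bar b\otimes g[v].
\]

Let $r_t=r+1/N$ and $w_t=r_t^{-\sigma}\min\{1,r_t/\ell\}^\kappa$. Since $\ell/r_t\le L$ and $2\gamma-2\kappa=\kappa$,
\begin{equation}\label{eq:w}
(\ell+r)^{-\sigma}\lesssim w_t,\qquad r_t^{-\sigma}\le L^\kappa w_t,\qquad w_t^2\lesssim L^\kappa r_t^{2-2\alpha}(\ell+r)^{-2\gamma}.
\end{equation}
By Lemma \ref{lem:background} (2) and $N=o(\ell^{-2})$,
\begin{equation}\label{eq:bw}
|\bar b|w_t\lesssim r^{-2\sigma}e^{-c_0t\mu(r)}+\min\{N^\sigma,r^{-2\sigma}\}\lesssim(\ell+r)^{-2\sigma}.
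\end{equation}

\begin{lem}\label{lem:g}
We have $|g[v](t)|\lesssim w_tM(t)$.
\end{lem}

\begin{proof}
Here $\ell$ and $N$ are evaluated at $t$. For $s\ge t/2$, we have $|\bar b(s)|\lesssim(\ell+r)^{-\sigma}$. For $s<t/2$, the same bound holds for $\sum_{2^j\ell<1}\bar b_j(s)$. We estimate these contributions by \eqref{eq:power} and the first part of Lemma \ref{lem:commutator}. In the remaining ones $(t-s)^{-1/(2\beta)}\approx N$. Since $0<\kappa<\min\{1,\sigma\}$,
\[
N\sum_{2^j\ell\ge1}|\Psi_j|\lesssim\sum_{2^j\ell\ge1}(2^j\ell)^{-\kappa}2^{j\sigma}\langle2^jr\rangle^{-d}\lesssim\min\{r^{-\sigma},\ell^{-\kappa}r^{\kappa-\sigma}\}.
\]
As $2\sigma<d$, the second part of Lemma \ref{lem:commutator} and \eqref{eq:power} finish the proof.
\end{proof}

For $Z=(Z_1,Z_2)\in X\times X$, let $\mathbf BZ=B_1Z_1+B_2Z_2$, where
\[
B_1Z_1=\cT\big(\pi_\infty\nabla Z_1^T+\rho\,\nabla Z_1P\big),\qquad B_2Z_2=4\beta\,\cT\big(\mu\rho\,(Z_2)_{rr}P\big).
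\]
The \emph{averaged operator} $\cL_\infty$ is defined by $\widetilde{\cL_\infty v}(t)=G\,\mathbf BZ[v](t)$.

Since $t\ell^{2\alpha-2}=\ell^{2\sigma}$, both $\nabla\widetilde{\cL v}$ and $\nabla\widetilde{\cL_\infty v}$ have the form
\begin{equation}\label{eq:form}
\cR\big(\pi_0\nabla Z_1^T+\Sigma_0\big),\qquad Z=Z[v](t),
\end{equation}
in the variable $y$. Here $\pi_0$ is $\ell^{2\sigma}\bar\pi$ or $G\pi_\infty$. By Lemmas \ref{lem:background} and \ref{lem:g} and \eqref{eq:bw},
\begin{equation}\label{eq:stress}
\begin{gathered}
|\pi_0\nabla Z_1^T|+|\Sigma_0|\lesssim\langle y\rangle^{-2\sigma}M,\qquad|\nabla_y\pi_0|\lesssim1,\\
|\Sigma_0|\lesssim\big(|y|^{-2\sigma}e^{-c_0\mu(y)}+\ell^{(1-m)\sigma}\big)M .
\end{gathered}
\end{equation}
As $2\sigma>2\alpha-2$, Lemma \ref{lem:Stokes} (1) and H\"older's inequality show that $\cL$ and $\cL_\infty$ are bounded on $Y$. They are Volterra operators: the $X$-norm of their value at time $t$ is $\lesssim t^{-1}\int_0^t\|v\|_X\,ds$.

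\subsection{Separation of a compact part}
For $\delta>0$, let $(\cL^\flat v)(t)=Q_{\delta\ell(t)}(\cL v)(t)$ and $\cL^\sharp=\cL-\cL^\flat$. We split $\cL_\infty$ in the same way.

\begin{lem}\label{lem:splitting}
For each $\nu>0$, there are $\delta,T_0>0$, a function $W(y)$ bounded above and below by positive constants, and a compact set $\cK\subset X_0$ such that the following hold for $T\le T_0$.
\begin{enumerate}
\item $\cL^\sharp$ and $\cL_\infty^\sharp$ have norm at most $1/2$ for $\|v\|_W=\esssup_{t<T}t^{-\nu}\|W\nabla\tilde v(t)\|_p$.
\item $t^{-\nu}\widetilde{\cL^\flat v}(t)\in\|v\|_Y\cK$ for all $v\in Y$ and $t<T$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (2) holds for any $\delta$, by \eqref{eq:stress} and Lemma \ref{lem:Stokes} (2). If $\alpha>1$, Part (1) holds with $W=1$ and small $\delta$, by Lemma \ref{lem:Stokes} (1).

Let $\alpha=1$ and $\epsilon_1>0$. Choose $R>1$ and a Lipschitz function $0\le\chi_1\le1$, supported in $R^{-1}\le|y|\le R$, such that $|\Sigma_0|\lesssim(\chi_1+\epsilon_1)M$ for small $t$. For $\Gamma>0$, put
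\[
W(y)=\min\{\max\{|y|,R^{-1}\},2R\}^\Gamma .
\]
This function is nondecreasing in $|y|$, and for $0<s\le1$,
\begin{equation}\label{eq:W}
(\chi_1(y)+\epsilon_1)W(y)\le\big(\max\{s^\theta,1/2\}^\Gamma+\epsilon_1\big)W(y/s^\theta).
\end{equation}
We now apply $W(I-Q_\delta)$ to \eqref{eq:form}. Modulo a gradient,
\[
\Div(\pi_0\nabla Z_1^T)=\nabla Z_1^T\nabla\pi_0-(\Div Z_1)\nabla\pi_0,
\]
so the first term gains a factor $\delta$ by Lemma \ref{lem:Stokes} (1). In the second term, move $W$ through $(I-Q_\delta)\cR$ by Lemma \ref{lem:Stokes} (3). Then move $(\chi_1+\epsilon_1)W$ through $\cA_{t-s}$ by \eqref{eq:A-weight}, noting that $(t-s)^{1/(2\beta)}/\ell\le1/L$. This gives
\[
\|W\nabla\widetilde{\cL^\sharp v}(t)\|_p\le C\ell^{-d/p}\int_0^t\big\|[(\chi_1+\epsilon_1)W](\cdot/\ell)\,\nabla v(s)\big\|_p\,ds+o(1)\,t^\nu\|v\|_W .
\]
Here $C$ does not depend on $\epsilon_1,R,\Gamma$, and $o(1)\to0$ as $\delta,T\to0$ with these fixed. By \eqref{eq:W}, the norm of $\cL^\sharp$ is at most
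\[
C\int_0^1\big(\max\{s^\theta,1/2\}^\Gamma+\epsilon_1\big)s^{\nu-1}ds+o(1).
\]
The same bound holds for $\cL_\infty^\sharp$. Choose $\epsilon_1$ small, then $\Gamma$ large, then $\delta$ and $T_0$ small.
\end{proof}

\subsection{Averaging}

\begin{lem}\label{lem:averaging}
Let $\cK'\subset X_0$ be compact. Then $\|(\cL-\cL_\infty)v\|_Y\to0$ as $T\to0$, uniformly over all $v\in Y$ with $t^{-\nu}\tilde v(t)\in\cK'$ for almost all $t$.
\end{lem}

\begin{proof}
Both operators are bounded, so we may assume that $\cK'$ is a finite set of divergence-free Schwartz fields. Fix $t$. The values $v(s)$ with $s<t/R$ contribute $O(R^{-\nu}t^\nu)$ to \eqref{eq:form} in $L_p$, so we may discard them for a fixed large $R$. Then the fields $t^{1-\nu}\ell^{-1}v(\ell\,\cdot,s)$ and $Z:=t^{-\nu}Z[v](t)$ range over a bounded subset of the Schwartz class.

After division by $t^\nu$, both stresses in \eqref{eq:form} are now bounded by $C\langle y\rangle^{-2\sigma}\in L_{p_*}$. It therefore suffices to compare them after multiplication by a fixed $\chi_2\in C_c^\infty(\R^d\setminus\{0\})$.

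By Taylor's formula and $|\bar b(s)|\lesssim_R\ell^{-\sigma}$,
\[
\cC_{t-s}(v(s),\bar b(s))=\partial_lv^i(s)\,(z_l\partial_iK_{t-s})*\bar b(s)+O\Big(t^{\nu-1}\ell^{-\sigma}\int\bar K_{t-s}\min\{1,|z|/\ell\}\,dz\Big).
\]
The Fourier transform of $z_l\partial_iK_\tau$ is $(2\beta\tau k_ik_l|k|^{2\beta-2}-\delta_{il})e^{-\tau|k|^{2\beta}}$. We use $\Div v=0$, $S(t-s)\bar b(s)=\bar b(t)$, $\zeta=\int_0^t(t-s)v\,ds$, and Lemma \ref{lem:background} (4). On the support of $\chi_2$, we obtain
\[
g[v](t)=2\beta\,\partial_l\zeta^i\,\mathcal M_{il}\bar b(t)+o(t^\nu\ell^{-\sigma})=2\beta t^\nu\mu(y)(Z_2)_{rr}\,\bar b(t)+o(t^\nu\ell^{-\sigma}).
\]
Up to a term that tends to $0$ uniformly, the difference of the two localized stresses is thus
\[
F_t=\chi_2\big(\nabla Z_1+4\beta\mu(Z_2)_{rr}I\big)\big(\ell^{2\sigma}\bar b\otimes\bar b-G\rho P\big).
\]
By Lemma \ref{lem:background}, $F_t$ and $\Div_yF_t$ are uniformly bounded. Moreover, $F_t\to0$ weakly along any sequence $t\to0$ and any choice of the fields $v$, because the first factor is bounded in $C^1$. For each $\delta'>0$, Lemma \ref{lem:Stokes} (1) and (2) give $\|(I-Q_{\delta'})\cR F_t\|_p\lesssim(\delta')^{2\alpha-1}$ and $\|Q_{\delta'}\cR F_t\|_p\to0$. Hence $\|\cR F_t\|_p\to0$.
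\end{proof}

\subsection{Instability}
Let $D=\theta(y\cdot\nabla-1)$. It generates a strongly continuous group of dilations on $X_0$, with $\|e^{\tau D}\|=e^{-\theta d\tau/p}$. If $v$ is divergence-free and $\tau=\log t$, then $Z=Z[v]$ satisfies
\begin{equation}\label{eq:Z}
\partial_\tau Z_1=DZ_1+\tilde v,\qquad\partial_\tau Z_2=(D-1)Z_2+Z_1
\end{equation}
in the mild sense. So $v=\cL_\infty v$ becomes $\partial_\tau Z=\mathbf AZ$, where
\[
\mathbf AZ=\big(DZ_1+G\,\mathbf BZ,\ (D-1)Z_2+Z_1\big).
\]
As a bounded perturbation of a generator, $\mathbf A$ generates a group on $X_0\times X_0$.

Any state can be reached from rest. Fix $h_1,h_2\in C_c^\infty(1/2,1)$ with $\int h_i\,ds=\delta_{i1}$ and $\int(1-s)h_i\,ds=\delta_{i2}$. For $Z^0\in X_0\times X_0$, put
\begin{equation}\label{eq:control}
f_{t_0}[Z^0](x,t)=\frac{\ell(t_0)}{t_0}\sum_{i=1}^2h_i(t/t_0)\,Z_i^0\big(x/\ell(t_0)\big).
\end{equation}
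This field $f$ is supported in $t_0/2<t<t_0$, and $Z[f](t_0)=Z^0$.

We use two facts from \cite[Sections IV.2 and V.3]{EN00}. First, the essential growth bound of a semigroup is unchanged by a compact perturbation of the generator. Second, if $\nu$ exceeds this bound, then the spectrum in $\operatorname{Re}z\ge\nu$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the growth bound on the complementary spectral subspace is less than $\nu$.

\begin{prop}\label{prop:instability}
The essential growth bound of $e^{\tau\mathbf A}$ is at most $0$. If $G$ is large, then $\mathbf A$ has an eigenvalue with real part greater than $1$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\nu>0$, and take $\delta,T_0$ from Lemma \ref{lem:splitting}. Define $\mathbf A^\sharp$ by replacing $\mathbf B$ with $(I-Q_\delta)\mathbf B$. Then $\mathbf A-\mathbf A^\sharp$ is compact by Lemma \ref{lem:Stokes} (2). For $t_0<T_0$, the equation
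\[
v=f_{t_0}[Z^0]+1_{t>t_0}\cL_\infty^\sharp v
\]
has a divergence-free solution on $(0,T_0)$ with $\|v\|_Y\lesssim t_0^{-\nu}\|Z^0\|$. By \eqref{eq:Z}, $Z[v](T_0)=e^{\tau\mathbf A^\sharp}Z^0$ with $\tau=\log(T_0/t_0)$. Hence $\|e^{\tau\mathbf A^\sharp}\|\lesssim e^{\nu\tau}$ for $\tau>0$. Since $\nu>0$ is arbitrary, the first assertion follows.

\emph{Step 2.} Fix a unit vector $e$. A field $a(r)e+a_1(r)Pe$ is divergence-free if and only if $a_1=ra'/(d-1)$. Let $X_1\subset X_0$ be the closed subspace of such fields. They are exactly the divergence-free fields $\mathbf M(y)e$ with $\mathbf M(Oy)=O\mathbf M(y)O^T$ for all orthogonal $O$. Since $e^{\tau D}$, $B_1$, and $B_2$ commute with the orthogonal group, they preserve $X_1$.

For $\xi\in X_1$,
\[
\nabla\xi=(a'e+a_1'Pe)\otimes\omega-\frac{a'}{d-1}\big[(\omega\cdot e)P+\omega\otimes Pe\big],\qquad\xi_{rr}=a'\,\omega\cdot e .
\]
Both $(\omega\cdot e)P$ and $\omega\otimes Pe$ annihilate $\omega$ and have divergence
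\[
\Theta=r^{-1}\big[Pe-(d-1)(\omega\cdot e)\omega\big].
\]
Using $\pi_\infty'=-(d-1)\rho/r$, we get
\begin{gather*}
\Div(\pi_\infty\nabla\xi^T)=\pi_\infty'\nabla\xi^T\omega=\rho a'\Theta=\Div(\rho\,\xi_{rr}P),\\
\Div(\rho\,\nabla\xi P)=-\frac2{d-1}\rho a'\Theta .
\end{gather*}
Therefore, on $X_1$,
\begin{equation}\label{eq:sector}
B_1=\frac{d-3}{d-1}J_\rho,\qquad B_2=4\beta J_{\mu\rho},\qquad\text{where }J_h\xi=\cT(h\,\xi_{rr}P).
\end{equation}

\emph{Step 3.} Let $h=\rho$ or $h=\mu\rho$. We claim that $J_h$ is compact on $X_1$ and has a positive eigenvalue. For $1<s<\infty$, the norm $\|\nabla\xi\|_s$ controls $a'$ and $ra''$ in $L_s(r^{d-1}dr)$. Hence
\begin{equation}\label{eq:radial}
|\xi_{rr}|\lesssim r^{-d/s}\|\nabla\xi\|_s,
\end{equation}
and $\xi\mapsto\xi_{rr}$ is compact for locally uniform convergence off the origin. Since $hr^{-d/p}\in L_{p_*}$, dominated convergence shows that $J_h$ is compact on $X_1$.

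Next, let $\mathcal H$ be the Hilbert space of divergence-free fields of the same form with $\nabla\xi\in\dot H^{\alpha-1}$. Since $P:\nabla\xi'=-\xi'_{rr}$ for $\xi'\in\mathcal H$,
\[
(J_h\xi,\xi')_{\dot H^\alpha}=\int h\,\xi_{rr}\,\xi'_{rr}\,dy .
\]
On $\mathcal H$, Sobolev's inequality lets us use \eqref{eq:radial} with $d/s=d/2+1-\alpha$, and then $hr^{-2d/s}\in L_1$. So $J_h$ is compact, self-adjoint, nonnegative, and nonzero on $\mathcal H$. It thus has an eigenvector $\xi$ with positive eigenvalue. By \eqref{eq:radial}, $|h\xi_{rr}|\lesssim\langle y\rangle^{-2\sigma}\in L_{p_*}$, so $\xi\in X_1$. This proves the claim.

\emph{Step 4.} Let $\operatorname{Re}z>0$. If $Z_2\ne0$ is a fixed point of the compact operator
\[
\mathbf K(z)=G(z+1-D)^{-1}(z-D)^{-1}B_2\qquad(d=3)
\]
on the complexification of $X_1$, then $((z+1-D)Z_2,Z_2)$ is an eigenvector of $\mathbf A$ with eigenvalue $z$. Here we used that $B_1=0$ on $X_1$ for $d=3$. Likewise, if $Z_1\ne0$ is a fixed point of
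\[
\mathbf K(z)=G(z-D)^{-1}\big[B_1+B_2(z+1-D)^{-1}\big]\qquad(d\ge4),
\]
then $(Z_1,(z+1-D)^{-1}Z_1)$ is an eigenvector.

Put $z=\sqrt G\lambda$ if $d=3$, and $z=G\lambda$ if $d\ge4$. As $G\to\infty$, $z(z-D)^{-1}\to I$ strongly, locally uniformly in $\operatorname{Re}\lambda>0$. Since $B_1$ and $B_2$ are compact on $X_1$, $\mathbf K(z)$ converges in norm, locally uniformly, to $\mathbf K_\infty(\lambda)=\lambda^{-2}B_2$ or $\lambda^{-1}B_1$, respectively. By \eqref{eq:sector} and Step 3, $I-\mathbf K_\infty(\lambda_*)$ has a nontrivial kernel for some $\lambda_*>0$.

Take a closed disc in $\operatorname{Re}\lambda>0$, centered at $\lambda_*$, on whose boundary $I-\mathbf K_\infty$ is invertible. Suppose that $I-\mathbf K$ were invertible on the whole disc along a sequence $G\to\infty$. The inverses would be uniformly bounded on the boundary, and so at $\lambda_*$ by the maximum principle. Then $I-\mathbf K_\infty(\lambda_*)$ would be injective, which is false. By the Fredholm alternative, for every large $G$ the operator $\mathbf K$ has a nonzero fixed point for some $\lambda$ in the disc. The real part of the corresponding $z$ tends to $\infty$ with $G$.
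\end{proof}

\section{Proof of Theorem \ref{thm:existence}}\label{sec:existence}

As in \cite{KK23}, we use Fourier truncation:
\begin{equation}\label{eq:truncated}
\partial_tb_R+\Lambda^{2\beta}b_R=\mathcal S_R\{u_R,b_R\},\qquad u_R=\cT(b_R\otimes b_R),\qquad b_R(0)=\mathcal S_Rb_0 .
\end{equation}
The function $\hat u_R$ is integrable and supported in $|k|\le2R$. So \eqref{eq:truncated} is a locally Lipschitz ODE for divergence-free fields in $\mathcal S_RL_2$. Since $\langle\{u_R,b_R\},b_R\rangle=-\|\Lambda^\alpha u_R\|_2^2$, its solution satisfies \eqref{eq:energy} with datum $\mathcal S_Rb_0$ and is global. Splitting frequencies at $|k|=1$ gives
\begin{equation}\label{eq:u-bound}
\|u_R\|_{L_2+L_\infty}\lesssim\|\Lambda^\alpha u_R\|_2+\|b_R\|_2^2 .
\end{equation}
Hence $\partial_tb_R$ is bounded in $L_2(0,T;H^{-n})$ for a large $n$ and every $T<\infty$.

By the Aubin-Lions and Arzel\`a-Ascoli theorems, along a subsequence, $b_R\to b$ strongly in $L_{2,\mathrm{loc}}(\R^d\times[0,\infty))$, and $b_R(t)\to b(t)$ weakly in $L_2$ for each $t$. By \eqref{eq:u-bound}, we may also assume that $u_R\to u$ weakly in $L_{2,\mathrm{loc}}$. This is enough for $u_R\otimes b_R\to u\otimes b$ in distributions, so the equation for $b$ holds.

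For a test field $\phi$, the Fourier transform of $\cT^*\phi$ is integrable. Thus $\cT^*\phi$ is continuous and vanishes at infinity. Since $b_R\otimes b_R$ is bounded in $L_\infty(0,\infty;L_1)$ and converges in $L_{1,\mathrm{loc}}$, we get $u=\cT(b\otimes b)$. The energy inequality follows by lower semicontinuity. \qed

\begin{rem*}
By the same argument, a sequence of Leray-Hopf solutions whose data converge in $L_2$ has a subsequence converging to a Leray-Hopf solution with the limiting datum.
\end{rem*}

\section{Proof of Theorem \ref{thm:uniqueness}}\label{sec:uniqueness}

Let $(u,b)$ be a weak solution. As above, $\partial_tb\in L_2(0,T;H^{-n})$, so we may test the equation with $\mathcal S_Rb$. By Lemma \ref{lem:product} and dominated convergence,
\[
\mathcal Q(b,b,b,\mathcal S_Rb)\to\mathcal Q(b,b,b,b)=-\|\Lambda^\alpha u\|_2^2\quad\text{in }L_1(0,T).
\]
This proves \eqref{eq:energy}. Together with weak continuity, it gives $b\in C([0,\infty);L_2)$.

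Let $b^1,b^2$ be two solutions with the same datum, and let $h=b^1-b^2$. Testing with $\mathcal S_Rh$ gives, in the same way,
\[
\frac12\frac d{dt}\|h\|_2^2+\|\Lambda^\beta h\|_2^2=\mathcal Q(h,b^1,b^1,h)+\mathcal Q(b^2,h,b^1,h)+\mathcal Q(b^2,b^2,h,h).
\]
Put $\phi=\|b^1\|_{H^\beta}+\|b^2\|_{H^\beta}\in L_2(0,T)$. By Lemma \ref{lem:product}, the right side is bounded by a finite sum of terms $C(\phi\|h\|_2)^{2-\vartheta}\|h\|_{H^\beta}^\vartheta$ with $0<\vartheta<2$. Young's inequality yields $\frac d{dt}\|h\|_2^2\le C(1+\phi^2)\|h\|_2^2$, and hence $h=0$. \qed

\section{Proof of Theorem \ref{thm:nonuniqueness}}\label{sec:nonuniqueness}

Fix $G$ as in Proposition \ref{prop:instability}. Choose $\nu\in(\kappa m\theta+3\eta,\kappa m\theta+4\eta)$ so that $\mathbf A$ has no spectrum on $\operatorname{Re}z=\nu$. Then $\nu<1$. With $\eps=\eps(t)=t^{\nu-\eta}$, we have
\begin{equation}\label{eq:exponents}
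\eps L^\kappa\le1,\qquad\eps^2L^\kappa\le t^{\nu+\eta},\qquad L^{-c}\le t^{\nu+\eta}.
\end{equation}
Let $\Pi$ be the real spectral projection of $\mathbf A$ for $\operatorname{Re}z>\nu$. Its range $V$ has finite positive dimension. There are $c_1>0$ and a Euclidean norm on $V$ such that
\begin{equation}\label{eq:dichotomy}
\|e^{\tau(\mathbf A-\nu)}(I-\Pi)\|\lesssim e^{-2c_1\tau}\quad(\tau\ge0),\qquad a\cdot(\mathbf A-\nu)a\ge c_1|a|^2\quad(a\in V).
\end{equation}
We extend $\Pi$ to a bounded map from $X\times X$ to $V$. By density, there is a linear map $\iota$ from $V$ to pairs of divergence-free Schwartz fields with $\Pi\iota=I$.

Below, $T$ is small, $0<t_0<T$, and $a_0\in V$ satisfies $|a_0|\le1$. Constants do not depend on $T,t_0,a_0$. We write $o(1)$ for a quantity that tends to $0$ as $T\to0$, uniformly in $t_0$ and $a_0$.

\subsection{Approximate solutions}
We first recall the local theory. For an integer $n\ge d$, Moser's product inequalities show that smooth solutions of $\partial_tb+\Lambda^{2\beta}b=\{u,b\}$ with $\Div u=0$ satisfy
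\begin{equation}\label{eq:Moser}
\frac12\frac d{dt}\|b\|_{\dot H^n}^2+\|b\|_{\dot H^{n+\beta}}^2\le C_n\big(\|\nabla u\|_\infty\|b\|_{\dot H^n}+\|b\|_\infty\|\nabla u\|_{\dot H^n}\big)\|b\|_{\dot H^n}.
\end{equation}
If $u=\cT(b\otimes b)$, then
\begin{equation}\label{eq:u-high}
\|\nabla u\|_{\dot H^n}\lesssim\|b\|_\infty\|b\|_{\dot H^{n+2-2\alpha}},\qquad\|u\|_\infty+\|\nabla u\|_\infty\lesssim\|b\|_{H^d}^2 .
\end{equation}
These bounds also hold for \eqref{eq:truncated}. Hence a datum in $\bigcap_nH^n$ has a local solution in this class, which continues as long as $\|b\|_{H^d}$ is bounded. Since $\cT$ maps $L_1\cap L_2$ into $H^1+W^{1,\infty}$, the difference of two such solutions obeys a linear Gronwall inequality in $L_2$. By interpolation, the solution depends continuously on its datum in every $H^n$.

Let $f=f_{t_0}[t_0^\nu\iota a_0]$, as in \eqref{eq:control}. Define $(u,b)$ as follows.
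\begin{itemize}
\item For $t\le t_0/2$, let $(u,b)=(0,\bar b)$.
\item For $t_0/2\le t\le t_0$, let $u=f$ and solve the linear equation $\partial_tb+\Lambda^{2\beta}b=\{f,b\}$.
\item For $t>t_0$, let $(u,b)$ be the smooth solution of \eqref{eq:SM} that starts from $b(t_0)$.
\end{itemize}
Let $\Phi$ be the flow of $u$, and set
\[
v=u\circ\Phi,\qquad\xi=\Phi-\mathrm{id}=\int_0^tv\,ds,\qquad F=I+\nabla\xi,\qquad g=F^{-1}(b\circ\Phi)-\bar b .
\]

\begin{lem}\label{lem:nonlinear}
Suppose that the solution exists up to $t_1\le T$ and that
\begin{equation}\label{eq:bootstrap}
\int_0^t\|\nabla u\|_\infty\,ds\le\eps(t)\qquad\text{for }t\le t_1 .
\end{equation}
If $T$ is small, then the following hold on $(0,t_1]$.
\begin{enumerate}
\item $v=f+1_{t>t_0}\cL v+v_{\mathrm{err}}$ with $\|v_{\mathrm{err}}\|_Y\lesssim T^\eta$.
\item $\|b\|_{H^n}\lesssim_nN^n$ for every integer $n\ge d$.
\item $\|\nabla u\|_\infty\lesssim t^{\nu-\eta/2-1}(1+\|v\|_Y)$.
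\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:bootstrap}, $\|\nabla\xi\|_\infty+\|M\|_\infty\lesssim\eps$.

\emph{The magnetic field.} Differentiating $F(s)^{-1}[S(t-s)b(s)]\circ\Phi_s$ in $s$, we obtain
\[
g(t)=\int_0^tF(s)^{-1}\,\cC_{t-s}(u(s),b(s))\circ\Phi_s\,ds .
\]
Change variables by the volume-preserving map $\Phi_s$. The integrand becomes an integral operator acting on $(\bar b+g)(s)$. With $z=\Phi_s(x)-\Phi_s(x')$, its kernel is
\begin{multline*}
F^{-1}(x)\Big(K_{t-s}(z)\big[(\nabla vF^{-1})(x')-(\nabla vF^{-1})(x)\big]\\
-\nabla K_{t-s}(z)\cdot[v(x')-v(x)]\,I\Big)F(x').
\end{multline*}
We have $|z-(x-x')|\lesssim\eps|x-x'|$. By \eqref{eq:kernel}, the kernel is $O(\|\nabla u(s)\|_\infty\bar K_{t-s}(x-x'))$, and it differs from the kernel of $\cC_{t-s}(v(s),\cdot)$ by $\eps$ times this bound.

So $g=\mathcal G(\bar b+g)$ for a linear Volterra operator $\mathcal G$. On $(0,t)$, it has norm $O(\eps(t))$ for the supremum norm and, by \eqref{eq:power}, for the norm $\sup_{x,s}r_s^\sigma|g(x,s)|$. Since $g$ is bounded and $|\bar b|\lesssim r_t^{-\sigma}$, the Neumann series gives $|g|\lesssim\eps r_t^{-\sigma}$. Comparing the two kernels then gives $|g-g[v]|\lesssim\eps^2r_t^{-\sigma}$. By Lemma \ref{lem:g}, \eqref{eq:w}, and \eqref{eq:exponents},
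\begin{equation}\label{eq:g-bounds}
|g-g[v]|\lesssim\eps^2L^\kappa w_t,\qquad|g|\lesssim\eps w_t,\qquad\|b\|_\infty^2\lesssim t^{-1}N^{2\alpha-2}\le N^d .
\end{equation}

\emph{Proof of (1).} Let $t>t_0$ and define
\[
\Sigma=\bar\pi\nabla\xi^T+\big[\nabla\xi\,(\bar b\otimes\bar b)+F(g\otimes\bar b+\bar b\otimes g+g\otimes g)+E\big]F^T .
\]
Since $b\circ\Phi=F(\bar b+g)$,
\[
(b\otimes b)\circ\Phi-\Sigma=(\bar b\otimes\bar b-\bar\pi I-E)F^T+\bar\pi I .
\]
Every tensor field $\mathbf S$ satisfies the Piola identity $\Div[(\mathbf SF^T)\circ\Phi^{-1}]=(\Div\mathbf S)\circ\Phi^{-1}$. Lemma \ref{lem:background} (3) therefore gives $\nabla u=\cR(b\otimes b)=\cR(\Sigma\circ\Phi^{-1})$, that is,
\begin{equation}\label{eq:Lagrangian}
\nabla v=\big[\big(\cR(\Sigma\circ\Phi^{-1})\big)\circ\Phi\big]F .
\end{equation}
By \eqref{eq:g-bounds}, \eqref{eq:w}, and \eqref{eq:bw}, we have $|\Sigma[v]|\lesssim\eps(\ell+r)^{-2\sigma}$ and
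\[
|\Sigma-\Sigma[v]|\lesssim(\ell+r)^{cm-2\sigma}+\eps^2L^\kappa r^{2-2\alpha}(\ell+r)^{-2\gamma}.
\]
These functions belong to $L_{p_*}$ because $0<d/p<2\gamma-m$. By scaling and \eqref{eq:exponents},
\[
\|\Sigma-\Sigma[v]\|_{p_*}\lesssim(L^{-c}+\eps^2L^\kappa)\frac{\ell^{d/p}}t\lesssim t^{\nu+\eta}\frac{\ell^{d/p}}t,\qquad\|\Sigma\|_{p_*}\lesssim\eps\frac{\ell^{d/p}}t .
\]
Now \eqref{eq:Lagrangian} and Lemma \ref{lem:Stokes} (1) and (4) give $\|\tilde v(t)-\widetilde{\cL v}(t)\|_X\lesssim t^{\nu+\eta}$.

For $t\le t_0$, we have $v_{\mathrm{err}}=f\circ\Phi-f$. Since $\tilde f$ is $O(t_0^\nu)$ in the Schwartz class, $\|\tilde v_{\mathrm{err}}\|_X\lesssim t_0^{2\nu}$ on $[t_0/2,t_0]$. This proves (1).

\emph{Proof of (2).} The $L_2$-estimate and \eqref{eq:bootstrap} give $\|b\|_2\lesssim1$. Let $e_n=N^{-n}\|b\|_{\dot H^n}$. Then $e_n\lesssim1$ for $t\le t_0/2$, by the smoothing of the heat flow. For later times,
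\[
\|b\|_\infty\|\nabla u\|_{\dot H^n}\lesssim t^{-1}N^n(1+e_n).
\]
For $t>t_0$, this follows from \eqref{eq:u-high}, \eqref{eq:g-bounds}, and interpolation with $L_2$. For $t\le t_0$, it follows from \eqref{eq:g-bounds} and $\|\nabla f\|_{\dot H^n}\lesssim t^{-1}N^{n-d/2}$. Interpolation also gives $\|b\|_{\dot H^{n+\beta}}^2\gtrsim t^{-1}e_n^{2\beta/n}\|b\|_{\dot H^n}^2$. Thus \eqref{eq:Moser} yields
\[
e_n'\le C\|\nabla u\|_\infty e_n+t^{-1}\big(C+Ce_n-C^{-1}e_n^{1+2\beta/n}\big).
\]
The last bracket is negative when $e_n$ is large. So \eqref{eq:bootstrap} implies that $e_n\lesssim1$.

\emph{Proof of (3).} The case $t\le t_0$ is clear. For $t>t_0$, split frequencies at $N^2$:
\[
\|\nabla u\|_\infty\lesssim N^{2d/p}\|\nabla u\|_p+N^{d-2n}\|\nabla u\|_{\dot H^n}.
\]
For $n=2d$, the last term is bounded by (2), \eqref{eq:u-high}, and \eqref{eq:g-bounds}. Also $N^{2d/p}\le t^{-\eta/2}$ and $\|\nabla u\|_p\lesssim\|\nabla v\|_p\le t^{\nu-1}\|v\|_Y$.
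\end{proof}

\subsection{Reduction to the unstable modes}
Fix the splitting of Lemma \ref{lem:splitting} for our $\nu$. As long as the solution exists, let $v_2$ be the solution of the linear Volterra equation
\[
v_2=f+1_{t>t_0}\big[\cL_\infty v_2+\cL^\flat(v-v_2)\big].
\]
It is divergence-free. Put $v_1=v-v_2$ and, for $t\ge t_0$,
\[
U(t)=t^{-\nu}Z[v_2](t),\qquad a(t)=\Pi U(t).
\]
By \eqref{eq:Z} and Lemma \ref{lem:splitting} (2),
\begin{equation}\label{eq:U}
\partial_\tau U=(\mathbf A-\nu)U+(h,0),\qquad U(t_0)=\iota a_0,\qquad h=t^{-\nu}\widetilde{\cL^\flat v_1}\in\|v_1\|_Y\cK .
\end{equation}

\begin{lem}\label{lem:reduction}
Let $T$ be small. As long as $t\le T$ and $|a|\le2$, the solution exists, \eqref{eq:bootstrap} holds, $\|v\|_Y\lesssim1$, and $\|v_1\|_Y=o(1)$.
\end{lem}

\begin{proof}
The bound \eqref{eq:bootstrap} holds strictly up to $t_0$. Suppose that it holds up to $t_1$ and that $|a|\le2$ on $[t_0,t_1]$. All $Y$-norms are taken on $(0,t_1)$. They are finite because $v$ and $v_2$ vanish for $t<t_0/2$.

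Let $Z$ range over a compact set and $\tau$ over $[0,\infty)$. By \eqref{eq:dichotomy}, the vectors $e^{c_1\tau}e^{\tau(\mathbf A-\nu)}(I-\Pi)Z$ form a relatively compact set, so their closed absolutely convex hull is compact. Duhamel's formula for \eqref{eq:U} and $|a|\le2$ then show that $U(t)/(1+\|v_1\|_Y)$ stays in a fixed compact set.

We have $t^{-\nu}\tilde v_2=G\,\mathbf BU+h$ for $t>t_0$, and $v_2=f$ before. Hence $t^{-\nu}\tilde v_2(t)\in(1+\|v_1\|_Y)\cK'$ for a compact set $\cK'\subset X_0$ independent of $T,t_0,a_0$. By Lemma \ref{lem:nonlinear} (1),
\[
v_1=1_{t>t_0}\big[\cL^\sharp v_1+(\cL-\cL_\infty)v_2\big]+v_{\mathrm{err}} .
\]
Lemmas \ref{lem:splitting} (1) and \ref{lem:averaging} give
\[
\|v_1\|_Y\le o(1)(1+\|v_1\|_Y)+CT^\eta .
\]
Thus $\|v_1\|_Y=o(1)$ and $\|v\|_Y\lesssim1$. By Lemma \ref{lem:nonlinear} (3),
\[
\int_0^t\|\nabla u\|_\infty\,ds\le Ct^{\nu-\eta/2}\le\eps(t)/2,
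\]
which improves \eqref{eq:bootstrap}. Lemma \ref{lem:nonlinear} (2) rules out blow-up, so a continuity argument completes the proof.
\end{proof}

\begin{lem}\label{lem:shooting}
Let $T$ be small. For every $t_0<T$ and every $a_*\in V$ with $|a_*|<1$, there is $a_0$ such that $|a|<1$ on $[t_0,T]$ and $a(T)=a_*$.
\end{lem}

\begin{proof}
By \eqref{eq:U} and Lemma \ref{lem:reduction}, $\partial_\tau a=(\mathbf A-\nu)a+o(1)$ while $|a|\le2$. By \eqref{eq:dichotomy}, $|a|$ is strictly increasing whenever $1/2\le|a|\le2$.

Let $t_*$ be the first time in $[t_0,T]$ at which $|a|=1$, and let $t_*=T$ if there is none. Since $a(t)$ depends continuously on $(t,a_0)$, the strict increase shows that $t_*$ is continuous in $a_0$. So $a_0\mapsto a(t_*)$ is a continuous map of the closed unit ball of $V$ into itself, and it is the identity on the boundary. By Brouwer's theorem, it is onto. If $a(t_*)=a_*$, then $t_*=T$ because $|a_*|<1$.
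\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:nonuniqueness}}
Fix a small $T$ and $|a_*|<1$. For each $t_0$, let $(u^{t_0},b^{t_0})$ be given by Lemma \ref{lem:shooting}, with Lagrangian velocity $v^{t_0}$. Since $\|v_1\|_Y=o(1)$,
\begin{equation}\label{eq:label}
\big|T^{-\nu}\Pi Z[v^{t_0}](T)-a_*\big|=o(1).
\end{equation}
We have $\int\|f\|_\infty\,dt\lesssim\ell(t_0)$ and $\int\|\nabla f\|_\infty\,dt\lesssim t_0^\nu$. The second bound gives $\|b^{t_0}(t)\|_2\le e^{Ct_0^\nu}\|b_0\|_2$ for $t\le t_0$. The first bound and the equation then give $b^{t_0}(t_0)\to b_0$ weakly as $t_0\to0$. Therefore $b^{t_0}(t_0)\to b_0$ strongly in $L_2$.

Continue each solution beyond $T$ by Theorem \ref{thm:existence}. After a time shift by $t_0$, these are Leray-Hopf solutions of \eqref{eq:SM} with data $b^{t_0}(t_0)$. By the remark in Section \ref{sec:existence}, a subsequence converges to a Leray-Hopf solution $(u,b)$ with datum $b_0$.

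By Lemma \ref{lem:nonlinear} (2) and the equation, $(u,b)$ is smooth on $(0,T]$, with $b(t)\in\bigcap_nH^n$. It therefore satisfies the energy identity between any two times in $(0,T]$. The energy inequality and weak continuity give $b(t)\to b_0$ in $L_2$ as $t\to0$. Hence \eqref{eq:energy} holds on $(0,T]$.

Along the subsequence, $u^{t_0}$ and $\nabla u^{t_0}$ converge locally uniformly on $\R^d\times(0,T]$. By \eqref{eq:bootstrap}, \eqref{eq:u-bound}, and the bounds on $f$,
\[
\int_0^t\big(\|u^{t_0}\|_\infty+\|\nabla u^{t_0}\|_\infty\big)\,ds\to0\quad\text{as }t\to0,\text{ uniformly in }t_0 .
\]
So the flows and their gradients converge locally uniformly on $\R^d\times[0,T]$ to the flow of $u$ and its gradient. Let $v$ be the Lagrangian velocity of $u$. The states $Z[v^{t_0}](T)$ are bounded in $X\times X$, and therefore converge weakly to $Z[v](T)$. Since $\Pi$ has finite rank, \eqref{eq:label} holds with $v$ in place of $v^{t_0}$.

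The vector $T^{-\nu}\Pi Z[v](T)$ is determined by $u$. Take any finite number of distinct points $a_*$ in the open unit ball of $V$. Choose $T$ so small that the error in \eqref{eq:label} is less than half their minimal distance. The resulting Leray-Hopf solutions are pairwise distinct, and they share the datum \eqref{eq:datum}, which does not depend on $T$. Hence this datum has infinitely many Leray-Hopf solutions with the stated properties.

Finally, \eqref{eq:SM} is invariant under
\[
(u,b)\mapsto\big(\lambda^{2\beta-1}u,\lambda^{\alpha+\beta-1}b\big)(\lambda x,\lambda^{2\beta}t).
\]
Since $\alpha+\beta-1<d/q\le d/2$, the norm of the rescaled datum in $L_2\cap L_q$ tends to $0$ as $\lambda\to\infty$. \qed

\appendix
\section{Proof of Lemma \ref{lem:background}}

Write $e_t(r)=e^{-c_0t\mu(r)}$, where $c_0>0$ is decreased finitely many times. Since $t\mu(r)=(\ell/r)^{2\gamma}$, for every $s>0$ we have
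\begin{equation}\label{eq:et}
r^{-s}e_t(r)+\int_r^\infty(r')^{-s-1}e_t(r')\,dr'\lesssim(\ell+r)^{-s}.
\end{equation}

\emph{Step 1: a single shell.} The operator $S(t)\Delta_j$ has kernel $N_j^d\mathbf k(N_jz)$, where every Schwartz seminorm of $\mathbf k$ is $O(\exp(-c'tN_j^{2\beta}))$ for some $c'>0$. Note that $N_j^{2\beta}=\mu(2^{-j})$. The bracket in \eqref{eq:datum} is divergence-free, has size $O(2^{j\sigma})$, and is supported in $1/2<2^jr<2$. This gives the bound for $\bar b_j$ in (1). The bound for
\[
(\Psi_j)_{il}=\Delta^{-1}(\partial_l\bar b_j^i-\partial_i\bar b_j^l)
\]
follows in the same way. Summing at $t=0$ gives $|b_0|\lesssim\min\{r^{-\sigma},r^{-d}\}$, so $b_0\in L_2\cap L_q$.

Suppose that $2^jr\notin[1/4,4]$. Then the kernel is evaluated only where $N_j|z|\gtrsim2^{jm}\langle2^jr\rangle$. Hence $\bar b_j$ and each of its derivatives are $O(4^{-j}\langle r\rangle^{-d-1})$ there. In particular, $b_0$ is smooth off the origin. Since $\bar b_j$ is odd, we also get $|\bar b_j|\lesssim2^{-j}r\langle r\rangle^{-d-1}$ in this region.

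Suppose that $2^jr\in[1/4,4]$, and let $\mathbf a=\chi(2^jr)r^{-\sigma}\Omega_n\omega$. For $|z|\le2^{-j-3}$,
\begin{align*}
|\mathbf a(x-z)-\mathbf a(x)|&\lesssim2^{j(\sigma-m)}|N_jz|,\\
|\phi_n(x-z)-\phi_n(x)+z\cdot\nabla\phi_n(x)|&\lesssim2^{-jm}|N_jz|^2 .
\end{align*}
For larger $z$, we use the rapid decay of $\mathbf k$. By the choice of $\psi$,
\begin{equation}\label{eq:WKB}
S(t)\Delta_j(\mathbf ae^{\pm i\phi_n})=e^{-t|\phi_n'|^{2\beta}}\mathbf ae^{\pm i\phi_n}+O(r^{m-\sigma}e_t).
\end{equation}
The same computation applies to $\mathcal M_{il}S(t)\Delta_j$. The main term then has the extra factor $|\phi_n'|^{2\beta}\omega_i\omega_l$, and the error has the extra factor $\mu(r)$. Here
\begin{equation}\label{eq:rate}
|\phi_n'|^{2\beta}=\mu(r)(1+nh)^{2\beta},\qquad h=cm\,r^{(1-c)m}.
\end{equation}

\emph{Step 2: the sum.} A field $f(r)\Omega_n\omega$ equals $\Omega_n\nabla f_1$ with $f_1$ radial, and radial multipliers preserve this form. Hence $\bar b=A(r,t)\omega$ with $A$ antisymmetric. Let $\chi_+=\sum_{j\ge0}\chi(2^jr)$ and
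\[
A_0=\sqrt G\,\chi_+r^{-\sigma}\sum_n\lambda_ne^{-t|\phi_n'|^{2\beta}}\cos\phi_n\,\Omega_n .
\]
By Step 1,
\begin{equation}\label{eq:A}
|A-A_0|\lesssim r^{m-\sigma}e_t1_{r\le4}+r\langle r\rangle^{-d-1},
\end{equation}
which proves (2).

Since $\bar b$ is tangent to spheres, $\Div(\bar b\otimes\bar b)=A^2\omega/r$. This equals $\Div\mathbf P$, where
\[
\mathbf P(r,t)=-\int_r^\infty A(r',t)^2\,\frac{dr'}{r'} .
\]
Put $\bar\pi=d^{-1}\operatorname{tr}\mathbf P$ and $E=\mathbf P-\bar\pi I$. All bounds in (3), except that for $E$, follow from \eqref{eq:A} and \eqref{eq:et}.

\emph{Step 3: the bound for $E$.} Replacing $A$ by $A_0$ changes $\mathbf P$ by $O((\ell+r)^{cm-2\sigma})$. Expand $A_0^2$. Its oscillating terms have phases $\phi=\phi_n+\phi_{n'}$, or $\phi=\phi_n-\phi_{n'}$ with $n\ne n'$. For $r\le2$, these satisfy $|\phi'|\gtrsim r^{-1-cm}$ and $|\phi''|\lesssim|\phi'|/r$. One integration by parts and \eqref{eq:et} show that they too contribute $O((\ell+r)^{cm-2\sigma})$.

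The rest of $-A_0^2$ is
\begin{equation}\label{eq:mean}
-\frac G2\chi_+^2r^{-2\sigma}\sum_n\lambda_n^2\exp\big(-2t\mu(1+nh)^{2\beta}\big)\Omega_n^2 .
\end{equation}
The polynomial $\sum\lambda_n^2z^n$ vanishes to order $n_1$ at each $n_0$-th root of unity other than $1$. Hence for every integer $0\le s<n_1$, the sum of $\lambda_n^2n^s$ over a residue class modulo $n_0$ does not depend on the class. For $s=0$, it equals $2$.

Expand the exponential in \eqref{eq:mean} in $h$ up to order $n_1-1$. By \eqref{eq:isotropy}, the result is a scalar multiple of $I$. The remainder is
\[
O(r^{-2\sigma}h^{n_1}e_t1_{r\le2})=O(r^{cm-2\sigma}e_t),
\]
because $(1-c)n_1\ge1$. With \eqref{eq:et}, this proves the bound for $E$.

\emph{Step 4: the limit.} By Step 3 and \eqref{eq:isotropy},
\[
\bar\pi=G(d-1)\int_r^\infty(r')^{-2\sigma-1}e^{-2t\mu(r')}dr'+O\big((\ell+r)^{cm-2\sigma}+(\ell+r)^{(1-c)m-2\sigma}\big).
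\]
The main term is $G\ell^{-2\sigma}\pi_\infty(y)$, which gives the first limit in (4). On compact subsets of $\{y\ne0\}$, we have $h\to0$ and $t\mu(r)=\mu(y)$. So \eqref{eq:WKB}, its version for $\mathcal M_{il}$, and \eqref{eq:rate} give the second limit.

For the third, \eqref{eq:A} lets us replace $\bar b$ by $A_0\omega$. In the variable $y$, the phases of the oscillating terms have derivative $\gtrsim L^c$, so these terms tend weakly to $0$. The other terms tend to
\[
\frac G2\rho(y)\sum_n\lambda_n^2\,\Omega_n\omega\otimes\Omega_n\omega=G\rho(y)P,
\]
by \eqref{eq:isotropy}. \qed

\begin{thebibliography}{99}

\bibitem{ABC22} D. Albritton, E. Bru\'e, and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier-Stokes equations}, Ann. of Math. (2) \textbf{196} (2022), 415--455.

\bibitem{BKS23} H. Bae, H. Kwon, and J. Shin, \emph{Global solutions to Stokes-Magneto equations with fractional dissipations}, arXiv:2310.03255.

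\bibitem{BFKK58} I. B. Bernstein, E. A. Frieman, M. D. Kruskal, and R. M. Kulsrud, \emph{An energy principle for hydromagnetic stability problems}, Proc. Roy. Soc. London Ser. A \textbf{244} (1958), 17--40.

\bibitem{CIJP26} M. Cadiot, A. D. Ionescu, H. Jia, and S. Palasek, \emph{On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier-Stokes equations, II}, arXiv:2611.27984.

\bibitem{C65} A. P. Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{53} (1965), 1092--1099.

\bibitem{CP25} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data}, Invent. Math. (2025), arXiv:2503.14699.

\bibitem{DL89} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.

\bibitem{EN00} K.-J. Engel and R. Nagel, \emph{One-parameter semigroups for linear evolution equations}, Graduate Texts in Mathematics 194, Springer, 2000.

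\bibitem{HQSZ26} T. Y. Hou, X. Qin, P. Song, and W. Zhang, \emph{A viscous cascade construction of nonunique Leray-Hopf solutions to the unforced 3D Navier-Stokes equations}, arXiv:2611.06117.

\bibitem{HWY25} T. Y. Hou, Y. Wang, and C. Yang, \emph{Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation}, arXiv:2509.25116.

\bibitem{JS15} H. Jia and V. \v Sver\'ak, \emph{Are the incompressible 3d Navier-Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. \textbf{268} (2015), 3734--3766.

\bibitem{KK23} H. Kim and H. Kwon, \emph{Global existence and uniqueness of weak solutions of a Stokes-Magneto system with fractional diffusions}, arXiv:2302.02046.

\bibitem{MRR14} D. S. McCormick, J. C. Robinson, and J. L. Rodrigo, \emph{Existence and uniqueness for a coupled parabolic-elliptic model with applications to magnetic relaxation}, Arch. Ration. Mech. Anal. \textbf{214} (2014), 503--523.

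\bibitem{M85} H. K. Moffatt, \emph{Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology. Part 1. Fundamentals}, J. Fluid Mech. \textbf{159} (1985), 359--378.

\bibitem{M21} H. K. Moffatt, \emph{Some topological aspects of fluid dynamics}, J. Fluid Mech. \textbf{914} (2021), P1.

\bibitem{T23} J. Tan, \emph{Weak solutions of Moffatt's magnetic relaxation equations}, arXiv:2311.18407.

\end{thebibliography}
\end{document}
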